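\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\X{\mathbb{X}}
\def\Z{\mathbb{Z}}
\def\Gm{\mathbb{G}_m}
\def\M{\mathcal{M}}
\def\Ecal{\mathcal{E}}
\def\Fcal{\mathcal{F}}
\def\Gcal{\mathcal{G}}
\def\Kcal{\mathcal{K}}
\def\Lcal{\mathcal{L}}
\def\Ocal{\mathcal{O}}
\def\Ycal{\mathcal{Y}}
\def\AS{\mathrm{AS}}
\def\Ai{\mathrm{Ai}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}

\title[The maximal order of partial Artin--Schreier sums]{The maximal order of partial sums in generic families of Artin--Schreier sums}
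\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Work of Lamzouri, of Autissier, Bonolis and Lamzouri, and of Lebreton predicts that the factor $\log p$ in the P\'olya--Vinogradov bound for incomplete exponential sums can be replaced by $\log\log p$. We prove this, unconditionally, for almost all polynomial phases of any sufficiently large fixed degree. If $r\geq 51$, then for almost all odd $g\in\F_p[X]$ of degree $2r+1$,
\[
\max_{a\in\F_p}\,\max_{x<p}\Big|\sum_{0\le n\le x}e^{2\pi i(g(n)+an)/p}\Big|
=\frac{2r}{\pi}\sqrt p\,\log\log p+O(\sqrt p).
\]
An upper bound of the same order holds for almost all polynomials of degree $d\geq 52$. The main ingredient is a vanishing theorem for the low degree cohomology of tensor products of shifted Airy sheaves on the space of polynomials. It is uniform in the number of factors and holds for every choice of distinct shifts.
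\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction}
Let $p$ be a prime, and write $e(t)=e^{2\pi it}$ and $e_p(n)=e(n/p)$. For a function $\varphi:\F_p\to\C$, put
\[
\M(\varphi):=\max_{0\le x<p}\Big|\frac1{\sqrt p}\sum_{0\le n\le x}\varphi(n)\Big|.
\]
To a polynomial $g\in\F_p[X]$ of degree $3\le d<p$ we attach the family and the complete Artin--Schreier sums
\[
\varphi_{g,a}(n):=e_p(g(n)+an),\qquad
\AS_g(a):=\frac1{\sqrt p}\sum_{n\in\F_p}\varphi_{g,a}(n)\qquad(a\in\F_p).
\]
Weil's bound $|\AS_g(a)|\le d-1$ and the method of P\'olya and Vinogradov give
\begin{equation}\label{PV}
\max_{a\in\F_p}\M(\varphi_{g,a})\ll_d\log p .
\end{equation}
For Dirichlet characters, Montgomery and Vaughan \cite{MV77} showed that the Generalized Riemann Hypothesis allows one to replace $\log p$ by $\log\log p$. Their argument rests on multiplicativity and says nothing about \eqref{PV}.

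The distribution of $\M(\varphi_{g,a})$ as $a$ varies is much better understood. For the Birch sums, that is for $g=X^3$, Kowalski and Sawin \cite{KS16} found the limit law. Lamzouri \cite{Lam20} and Bonolis \cite{Bon22} produced values of size $\gg\log\log p$, and Lamzouri conjectured that this is the maximal order. When $g$ is odd of degree $2r+1$, Autissier, Bonolis and Lamzouri \cite{ABL21} proved that the proportion of $a$ with $\M(\varphi_{g,a})>V$ is
\[
\exp\Big(-\exp\Big(\frac{\pi V}{2r}+O(1)\Big)\Big)
\quad\text{for}\quad
1\ll V\le\frac{2r}{\pi}(\log\log p-2\log\log\log p)-O(1).
\]
Lebreton \cite{Leb26} recently obtained an asymptotic formula for the logarithm of this proportion. Extrapolating these results until the proportion reaches $1/p$, as in \cite[Section 1.1]{ABL21} and \cite[Remark 1]{Leb26}, leads to the prediction
\begin{equation}\label{prediction}
\max_{a\in\F_p}\M(\varphi_{g,a})=\frac{2r}{\pi}\log\log p+O(1).
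\end{equation}
The hypotheses behind these distribution theorems cannot imply \eqref{prediction}, since \cite{ABL21} contains an artificial family which satisfies them and for which the P\'olya--Vinogradov bound is attained. The order of magnitude of the left-hand side of \eqref{prediction} is recorded as unknown in \cite[Section 1.2]{Leb26}.

\subsection{Main results}
Throughout the paper $r\geq 51$ is an integer, $0<\varepsilon<1/2$, and
\[
\kappa:=\lceil r/25\rceil\geq 3 .
\]
Implied constants depend only on $r$ and $\varepsilon$, and $p$ is large in terms of them. We fix an arbitrary leading coefficient $c\in\F_p^*$. Our first result is that \eqref{prediction} holds for almost every $g$.

\begin{thm}\label{thm odd}
Among the odd polynomials $g\in\F_p[X]$ of degree $2r+1$ with leading coefficient $c$, all but a proportion $O(p^{1-\kappa/2+\varepsilon})$ satisfy
\[
\max_{a\in\F_p}\M(\varphi_{g,a})=\frac{2r}{\pi}\log\log p+O(1).
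\]
\end{thm}

An upper bound of the same order holds without the parity condition.

\begin{thm}\label{thm all}
Among the polynomials $g\in\F_p[X]$ of degree $r+1$ with leading coefficient $c$, all but a proportion $O(p^{1-\kappa/2+\varepsilon})$ satisfy
\[
\max_{a\in\F_p}\M(\varphi_{g,a})\le\frac{4r}{\pi^2}\log\log p+O(1).
\]
\end{thm}

We treat the two cases together. Let $\nu\in\{1,2\}$ and $d=\nu r+1$, and put
\[
\Gcal:=\Big\{cX^d+\sum_{0\le l<r}a_lX^{\nu l+1}\;:\;a_l\in\F_p\Big\}.
\]
Thus $\nu=2$ in Theorem \ref{thm odd}, and $\nu=1$ in Theorem \ref{thm all}, where the constant term plays no role. We write $\E_g$ for the average over $g\in\Gcal$. The upper bounds come from the fact that the complete sums cancel in \emph{every} interval which is long compared with $\log p$.

\begin{thm}\label{thm short}
There is $\delta=\delta(r,\varepsilon)>0$ such that all but a proportion $O(p^{1-\kappa/2+\varepsilon})$ of the $g\in\Gcal$ have the following property. For every set $I$ of $H\le p$ consecutive integers and every real $t$,
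\[
\sum_{h\in I}\AS_g(h)e(ht)\ll H\Big(\frac{\log p}{H}\Big)^{\delta}.
\]
\end{thm}

To control all intervals at once we must detect events of probability less than $1/p$. The usual estimates for sums of products of trace functions \cite{FKM15} come from the vanishing of one cohomology group and save only $p^{-1/2}$. The heart of the paper is the following stronger estimate.

\begin{thm}\label{thm moments}
There is a constant $C=C(r)$ such that, for every even $k\geq2r$ and all distinct $h_1,\dots,h_k\in\F_p$,
\[
\Big|\E_g\prod_{i\le k/2}\AS_g(h_i)\prod_{i>k/2}\overline{\AS_g(h_i)}\Big|\le C^kp^{-\kappa/2}.
\]
\end{thm}

\begin{rem}
Let $1\le m<\kappa/2$. By a union bound, for all but a proportion $O(p^{m-\kappa/2+\varepsilon})$ of the choices of $(a_m,\dots,a_{r-1})$, the conclusions of Theorems \ref{thm odd}--\ref{thm short} hold for every $(a_0,\dots,a_{m-1})\in\F_p^m$.
\end{rem}

\begin{rem}
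We have not optimized the number $51$, but the method needs many parameters and does not reach Birch or Kloosterman sums. It does not prove \eqref{prediction} for a prescribed $g$, and it does not identify the bounded term.
\end{rem}

\subsection{The method and related work}
The stratification theorems of Fouvry and Katz \cite{FK01} and of Xu \cite{Xu20} (see \cite{BKW25} for a survey) give strong cancellation in sums with several parameters, for a fixed number of shifts lying outside a subvariety. We need $k$ as large as a multiple of $\log p$, with all the $h_i$ in an interval of comparable length. Such shifts satisfy a great many additive relations and are far from generic. It is therefore essential that Theorem \ref{thm moments} has no exceptional tuples.

We deduce Theorem \ref{thm moments} from a vanishing theorem for cohomology (Theorem \ref{thm vanishing}). A scaling argument reduces it to a problem on the space of pairs formed by a polynomial and $k$ of its critical points. Averaging over the polynomial produces a complete intersection, and this shows that a class of low degree is detected where nearly all the critical points are used. A Lefschetz argument shows that it is still detected after we force many pairs of critical points to collide. Near each collision the sums behave like cubic sums with distinct shifts, which are independent. Hence each collision raises the lowest possible degree by one, and the class must vanish.

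Sawin used vanishing cycles on complete intersections defined by symmetric functions in \cite{Saw21}. In \cite{Saw18} he proposed a vanishing hypothesis for the cohomology attached to a single sheaf in a closely related family. In topology, vanishing theorems for braid groups with twisted coefficients have been applied to character sums over function fields; see for instance \cite{ES26} and \cite{Ma26}. We do not use these results, but our argument is in their spirit. The separation of small and large frequencies in Section \ref{sec upper} follows \cite{Lam20} and \cite{ABL21}.

In Section \ref{sec analytic} we deduce Theorems \ref{thm odd}--\ref{thm short} from Theorem \ref{thm moments}. Sections \ref{sec global} and \ref{sec local} contain the global and the local parts of the proof of Theorem \ref{thm moments}.

\section{The size of the maximum of the partial sums}\label{sec analytic}

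In this section $N:=d-1$ and $L:=\log p$.

\subsection{Proof of Theorem \ref{thm short}}
Expanding a high moment produces repeated shifts, to which Theorem \ref{thm moments} does not apply. We avoid them by rounding each term at random to $\pm1$.

\begin{lem}\label{lem moment}
There is $C_1=C_1(r)$ such that, if $I$ is a set of $H\le p$ consecutive integers and $2r\le k\le H/2$, then
\[
\E_g\sup_t\Big|\frac1H\sum_{h\in I}\AS_g(h)e(ht)\Big|^{2k}
\le kHC_1^k\Big(\Big(\frac kH\Big)^{k/2}+p^{-\kappa/2}\Big).
\]
\end{lem}

\begin{proof}
Let $D(t)$ be the expression inside the absolute value. Since $D^k$ has at most $kH$ nonzero Fourier coefficients, $\sup|D|^{2k}\le kH\int_0^1|D|^{2k}$. It therefore suffices to bound $\E_g|D(t)|^{2k}$ for a fixed $t$.

Let $\theta$ be uniform on $[0,1]$ and put $Y_h=N^{-1}\Re\big(e(\theta+ht)\AS_g(h)\big)\in[-1,1]$. Given $(g,\theta)$, let $\xi_h\in\{\pm1\}$ be independent with means $Y_h$. By Jensen's inequality,
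\[
\frac{|D(t)|^{2k}}{(2N)^{2k}}
\le\E_\theta\Big(\frac1H\sum_{h\in I}Y_h\Big)^{2k}
\le\E_\theta\E_\xi\Big(\frac1H\sum_{h\in I}\xi_h\Big)^{2k}
=\E_\theta\E_B\prod_{h\in B}Y_h .
\]
Here $B$ is the set of values taken an odd number of times by $2k$ independent uniform samples from $I$.

If $|B|\geq2r$, the average over $\theta$ retains only products of the shape in Theorem \ref{thm moments}. Thus $|\E_g\E_\theta\prod_{h\in B}Y_h|\le C^{2k}p^{-\kappa/2}$. If $|B|<2r$, we bound the product by $1$. In this case at least $k-r\geq k/2$ of the samples repeat an earlier one, an event of probability at most $4^k(2k/H)^{k/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm short}]
Write $H=ML$. If $M<e^{4r}$, Weil's bound suffices. Suppose that $M\geq e^{4r}$ and $H\le p^{\varepsilon/4}$, and take $k=\lceil2rL/\log M\rceil$. Then
\[
2r\le k\le\frac{4rL}{\log M}\le L,\qquad\Big(\frac kH\Big)^{k/2}\le M^{-k/2}\le p^{-r}.
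\]
Put $\delta_0=\varepsilon/(32r)$. By Lemma \ref{lem moment} and Markov's inequality, the proportion of $g$ with $\sup|D|>C_1^{1/2}M^{-\delta_0}$ is at most
\[
2kHM^{2\delta_0k}p^{-\kappa/2}\le2Lp^{\varepsilon/2-\kappa/2}.
\]
There are at most $p^{1+\varepsilon/4}$ such intervals modulo $p$. Outside an admissible set of $g$, the theorem therefore holds with exponent $\delta_0$ for all $H\le p^{\varepsilon/4}$.

A longer interval splits into intervals of length $\lfloor p^{\varepsilon/4}\rfloor$ and one shorter interval. Its sum is then $\ll Hp^{-\varepsilon\delta_0/5}$, so we may take $\delta=\varepsilon\delta_0/5$.
\end{proof}

\subsection{The upper bounds in Theorems \ref{thm odd} and \ref{thm all}}\label{sec upper}
The discrete Plancherel formula gives (see \cite[Section 2]{ABL21}), for $0\le t<1$,
\begin{equation}\label{Plancherel}
\frac1{\sqrt p}\sum_{0\le n\le pt}\varphi_{g,a}(n)
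=\sum_{1\le|h|<p/2}\frac{e(ht)-1}{2\pi ih}\,\AS_g(a-h)+O(1).
\end{equation}
Let $g$ satisfy the conclusion of Theorem \ref{thm short}. By partial summation, uniformly in $a$ and $t$, the terms with $|h|>L$ contribute
\[
\ll1+\int_L^\infty\Big(\frac Lu\Big)^{\delta}\frac{du}{u}\ll1.
\]

If $\nu=2$, the sums $\AS_g(h)$ are real. By \cite[Theorem 2.1]{ABL21}, for all real $y_h\in[-1,1]$ we have
\[
\Big|\sum_{1\le|h|\le L}\frac{e(ht)-1}{h}\,y_h\Big|\le2\log L+O(1).
\]
The remaining terms of \eqref{Plancherel} thus contribute at most $\frac N\pi\log L+O(1)$, as required.

If $\nu=1$, they contribute at most
\[
\frac{2N}{\pi}\sum_{1\le h\le L}\frac{|\sin\pi ht|}{h}\le\frac{4N}{\pi^2}\log L+O(1).
\]
Here we used $|\sin\pi u|=\frac2\pi-\frac4\pi\sum_{j\geq1}\frac{\cos2\pi ju}{4j^2-1}$ and Young's inequality $\sum_{h\le L}\frac{\cos hv}{h}\geq-1$. This proves Theorem \ref{thm all} and the upper bound in Theorem \ref{thm odd}.

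\subsection{The lower bound in Theorem \ref{thm odd}}
Let $\nu=2$ and $g\in\Gcal$. A lower bound $(2r/\pi+o(1))\log\log p$ is given in \cite{ABL21}. We obtain the error $O(1)$ from the same algebraic input, using a weight of Riesz product type.

By Katz \cite[7.13, Sp-Example (2)]{Kat90}, for $p$ large in terms of $r$, the normalized Fourier transform $\Kcal$ of the Artin--Schreier sheaf of $g$ is lisse of rank $N$ on $\A^1$. Its slopes at infinity are $d/N$, and its arithmetic and geometric monodromy groups are $\mathrm{Sp}_N$.

No nontrivial translate of $\Kcal$ is geometrically a rank one twist of $\Kcal$. Indeed, taking determinants shows that the twist has order dividing $N$, so it is trivial on $\A^1$, and Fourier inversion then gives a contradiction. The Goursat--Kolchin--Ribet criterion \cite[1.8.2]{Kat90}, the Euler--Poincar\'e formula and Deligne's theorem \cite{Del80} now give, for all $k$ and all $h_1,\dots,h_k\in\F_p$,
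\begin{equation}\label{Law}
\frac1p\sum_{a\in\F_p}\prod_{i=1}^k\AS_g(a-h_i)=\E\prod_{i=1}^k\X(h_i)+O(N^kp^{-1/2}).
\end{equation}
The $\X(h)$ are independent copies of the trace $\X$ of a Haar random element of $\mathrm{USp}_N$.

Put $M_k=\E(N+\X)^k\geq N^k$. Since $\P(\X>N-u)\gg u^{O(1)}$ for $0<u\le1$,
\[
\frac{M_{k+1}}{M_k}\geq M_k^{1/k}\geq\Big(2N-\frac1k\Big)\P\Big(\X>N-\frac1k\Big)^{1/k}\geq2N-O(k^{-1/2}).
\]
Let $H=L/100$. For odd $h$ with $|h|\le H$, put $k_h=\lceil(H/|h|)^{1/2}\rceil$, so that $\sum k_h\le8H$. Give each $a\in\F_p$ the weight
\[
W(a)=\prod_{|h|\le H,\ h\text{ odd}}\big(N+\sgn(h)\AS_g(a-h)\big)^{k_h}\geq0 .
\]
Expand the product and apply \eqref{Law}, noting that $2^{8H}\le p^{1/6}$. The weighted mean of $\sgn(h)\AS_g(a-h)$ is $M_{k_h+1}/M_{k_h}-N+O(p^{-1/3})$ if $h$ occurs in $W$. It is $O(p^{-1/3})$ for every other $|h|<p/2$. Hence the weighted mean of the imaginary part of \eqref{Plancherel} at $t=1/2$ is at least
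\[
\sum_{|h|\le H,\ h\text{ odd}}\frac{N-O\big((|h|/H)^{1/4}\big)}{\pi|h|}-O(1)=\frac N\pi\log L-O(1).
\]
This completes the proof of Theorem \ref{thm odd}.

\section{Vanishing of cohomology in low degree}\label{sec global}

\subsection{Statement, and proof of Theorem \ref{thm moments}}
From now on we work over $\Bbbk=\overline{\F}_p$, with $p>d$. Fix a prime $\ell\equiv1\pmod p$ and a nontrivial character $\psi:\F_p\to\F_\ell^*$. Sheaves are \'etale sheaves of $\F_\ell$-vector spaces, and $\Lcal(\Phi)$ is the Artin--Schreier sheaf attached to $\psi$ and a function $\Phi$. For $P=\sum_{l=0}^rP_lT^l$, put
\[
f_P(x):=\sum_{l=0}^r\frac{P_l\,x^{\nu l+1}}{\nu l+1},\qquad\text{so that}\qquad f_P'(x)=P(x^\nu).
\]
We regard $\P^r$ as the space of nonzero $P$ up to scalars, and $\A^r=\{P_r\neq0\}$ as the space of monic $P$ of degree $r$.

\begin{thm}\label{thm vanishing}
Let $k\geq2r$, let $h_1,\dots,h_k\in\F_p$ be distinct, and let $\omega_1,\dots,\omega_k\in\{\pm1\}$ have sum $0$. Then
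\[
H^n\Big(\A^k\times\A^r,\ \Lcal\Big(\sum_{i=1}^k\omega_i\big(f_P(x_i)+h_ix_i\big)\Big)\Big)=0\qquad\text{for }n<k+\kappa .
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm moments}]
The elements of $\Gcal$ are the polynomials $cd\,f_P$ with $P\in\A^r(\F_p)$. After rescaling the additive character and the $h_i$, the average to be estimated is $p^{-r-k/2}$ times the exponential sum over $\F_p^{k+r}$ with the phase of Theorem \ref{thm vanishing}.

Apply that theorem to $\psi^{-1}$. By Poincar\'e duality, $H^n_c=0$ for $n>k+2r-\kappa$. The same holds for the Artin--Schreier sheaf with coefficients in $\Z_\ell$, because its $H_c^n$ modulo $\ell$ embeds in the group just considered. By \cite{Del80}, all Frobenius eigenvalues therefore have modulus at most $p^{(k+2r-\kappa)/2}$. By Katz's bound for sums of Betti numbers \cite[Theorem 12]{Kat01}, their number is at most $C_d^{k+r}$, where $C_d$ depends only on the degree $d$ of the phase. The trace formula completes the proof.
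\end{proof}

\subsection{Preliminary results}
We use four standard facts. All complexes on varieties are bounded and constructible.

\smallskip
\noindent\textbf{(P1) Depth} \cite[Sections 4.0--4.2]{BBD82}.
We say that a complex $K$ on $X$ has \emph{depth $\geq n$} if $K\in{}^pD^{\geq n}(X)$. Equivalently, its Verdier dual satisfies $\dim\operatorname{supp}\mathcal H^i(\mathbb DK)\le-n-i$ for all $i$. A lisse sheaf on a smooth variety of dimension $n$ has depth $\geq n$. The property is preserved by $u^*$ and $Ru_*$ for an open immersion $u$. Pulling back to $X\times\A^q$ increases the depth by $q$. Restricting to a closed subset defined locally by $q$ equations lowers it by at most $q$. Finally, if $K$ has depth $\geq n$ and $X'\subset X$ is closed, then
\[
H^i(X,K)\to H^i(X\setminus X',K)\quad\text{is injective for }i<n-\dim X'.
\]

\noindent\textbf{(P2) Contraction} (compare \cite{Spr84}).
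Let $\Gm$ act linearly with positive weights on an affine space $V$. Let $X\to V$ be proper and equivariant, and let $K$ be an equivariant complex on $X$. If $X'\subset X$ is closed, stable, and contains the fibre over $0$, then $R\Gamma(X,K)\to R\Gamma(X',K)$ is an isomorphism.

Indeed, by proper base change it suffices to show that $R\Gamma(V,K)=0$ for an equivariant $K$ on $V$ with $K_0=0$. The pullback of $K$ by the action $\A^1\times V\to V$ is $u_!\F_\ell\boxtimes K$, where $u:\Gm\to\A^1$. This has no cohomology, and the action has a section.

\smallskip
\noindent\textbf{(P3) Non-stationary phase} \cite[Th\'eor\`eme 1.3.1.2]{Lau87}.
Let $X\to S$ be smooth, let $u$ be a function on $S$ and $G$ a function on $X$, and let $j$ be the inclusion of $\{u\neq0\}$ in $X$. Suppose that $u(x)=0$ and that $dG\neq0$ at $x$ in $\Omega_{X/S}$. Then $j_!\Lcal(G/u)$ is universally locally acyclic over $S$ near $x$. In particular $(Rj_*\Lcal(G/u))_x=0$, and the nearby cycles vanish at $x$ when $S$ is a trait.

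\smallskip
\noindent\textbf{(P4) Completion} (Gabber's formal base change theorem, see \cite{Fuj95}).
Let $j:U\to X$ be an open immersion of varieties, $\Lcal$ a constructible sheaf on $U$, and $x$ a closed point of $X$. Then $(Rj_*\Lcal)_x=R\Gamma(\Spec\widehat\Ocal_{X,x}\times_XU,\Lcal)$.

\subsection{The complex at infinity}
Let $\Ycal=\A^k\times\P^r\times\A^1$, with coordinates $(x,P,s)$. Let $j$ be the inclusion of $\Ycal^\circ=\{sP_r\neq0\}$. On $\Ycal^\circ$ consider the function
\begin{equation}\label{def Phi}
\Phi:=\frac1{P_rs^d}\sum_{i=1}^k\omega_if_P(x_i)+\frac1s\sum_{i=1}^k\omega_ih_ix_i .
\end{equation}
It is invariant under the action $\alpha\cdot(x,P(T),s)=(\alpha x,P(\alpha^{-\nu}T),\alpha s)$ of $\Gm$. For $s=1$ it is the phase of Theorem \ref{thm vanishing}. Put
\[
Y:=\{s=0\}=\A^k\times\P^r,\qquad\Fcal:=(Rj_*\Lcal(\Phi))|_Y,
\]
and let $\pi:Y\to\A^k$ be the projection. By (P2) for $\Ycal\to\A^{k+1}$, we have $H^n(Y,\Fcal)=H^n(\Ycal^\circ,\Lcal(\Phi))$. The action identifies $\Ycal^\circ$ with $\A^k\times\A^r\times\Gm$, so the group in Theorem \ref{thm vanishing} is a direct summand of $H^n(Y,\Fcal)$. It therefore suffices to prove that
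\begin{equation}\label{goal}
H^n(Y,\Fcal)=0\qquad\text{for }n<k+\kappa.
\end{equation}
We deduce this from two propositions.

\begin{pro}\label{pro depth}
Both $\Fcal$ and $R\pi_*\Fcal$ have depth $\geq k+r$.
\end{pro}

Let $\Gamma\subset Y$ be the closed set where $P(x_i^\nu)=0$ for all $i$. At a point $(x,P)$, we call a root of $P$ \emph{occupied} if it is one of the $x_i^\nu$. Write $P$ as a constant times $\Pi\Sigma$, where $\Pi$ and $\Sigma$ are monic and $\Sigma$ is the product of $T-z$ over the nonzero simple roots $z$ of $P$. We call $P$ \emph{exceptional} if there is a nonzero polynomial $\Theta$ with $\deg\Theta<\deg\Pi$ such that every root of $\Sigma$ has the form $y^\nu$, where
\begin{equation}\label{exceptional}
b\,\Pi(y^\nu)=\nu y^{\nu-1}\Theta(y^\nu)\qquad\text{for some }b\in\F_p.
\end{equation}
Comparing degrees shows that none of these $p$ equations in $y$ holds identically. So the pair $(\Pi,\Theta)$ leaves finitely many possibilities for $\Sigma$. Consequently
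\begin{equation}\label{dim exceptional}
\dim\{P\in\P^r\;:\;P\text{ exceptional},\ \deg\Pi\le D\}\le2D.
\end{equation}

\begin{pro}\label{pro stalk}
The complex $\Fcal$ vanishes outside $\Gamma$. Let $(x,P)\in\Gamma(\Bbbk)$, where $P$ is not exceptional and $2\deg\Pi\le\deg P$. If $P$ has $n'$ occupied nonzero roots of multiplicity exactly two, then $\Fcal_{(x,P)}$ is concentrated in degrees $\geq k+n'$.
\end{pro}

\subsection{Proof of Theorem \ref{thm vanishing}}
Let $n<k+\kappa$ and put $q=4(\kappa-1)$. Since $r\geq25\kappa-24$, we have
\begin{equation}\label{numerics}
r-q-\kappa\geq20(\kappa-1).
\end{equation}

\smallskip
\noindent\emph{Step 1: nearly all roots are occupied.}
Let $W\subset\A^k$ be the closed set where the $x_i^\nu$ take at most $r-\kappa$ distinct values. It has dimension $r-\kappa$. Put $U=\Gamma\setminus\pi^{-1}(W)$. By (P1) applied to $R\pi_*\Fcal$, the restriction $H^n(Y,\Fcal)\to H^n(U,\Fcal)$ is injective.

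Let $\overline U$ be the closure of $U$, let $u:U\to\overline U$ be the inclusion, and put $\Fcal'=Ru_*(\Fcal|_U)$. This complex is equivariant and has depth $\geq k+r$. We have shown that the composite
\begin{equation}\label{step1}
H^n(Y,\Fcal)\to H^n(\overline U,\Fcal)\to H^n(\overline U,\Fcal')
\end{equation}
is injective.

At each point of $U$ there is a set $I$ of $r-\kappa+1$ indices such that
\begin{equation}\label{occupied}
\prod_{i\in I}(T-x_i^\nu)\ \text{ divides }\ P.
\end{equation}
This is a closed condition, so it holds on $\overline U$. On $\overline U$ we therefore have $\deg P\geq r-\kappa+1$, and the unoccupied roots have total multiplicity at most $\kappa-1$.

\smallskip
\noindent\emph{Step 2: forcing collisions.}
Let $\A^q$ be the space of monic polynomials $Q$ of degree $q$, where $\alpha\in\Gm$ acts by multiplying the roots by $\alpha^\nu$. Put
\[
Z:=\{(x,P,Q)\in\overline U\times\A^q\;:\;Q^2\text{ divides }P\},
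\]
and let $\Fcal_Z$ and $\Fcal'_Z$ be the pullbacks of $\Fcal$ and $\Fcal'$ to $Z$.

By \eqref{occupied}, $T^{2q}$ divides $P$ whenever $(0,P)\in\overline U$. So $Z$ contains the whole fibre of $\overline U\times\A^q\to\A^k\times\A^q$ over the origin $(0,T^q)$. By homotopy invariance and (P2),
\begin{equation}\label{step2}
H^n(\overline U,\Fcal')\xrightarrow{\ \sim\ }H^n(Z,\Fcal'_Z).
\end{equation}
Locally, $Z$ is cut out by the $2q$ coefficients of the remainder of $P$ modulo $Q^2$. Hence $\Fcal_Z'$ has depth $\geq k+r-q$.

Let $E\subset\P^r$ be the closure of the union of two sets: the $P$ with at most $r-q-\kappa$ distinct nonzero roots, and the exceptional $P$ with $\deg\Pi\le10(\kappa-1)$. By \eqref{dim exceptional} and \eqref{numerics}, $\dim E\le r-q-\kappa$. Let $Z^\circ\subset Z$ be the open set where $P\notin E$. The map $Z\to\P^r$ has finite fibres, so (P1) shows that
\begin{equation}\label{step3}
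H^n(Z,\Fcal'_Z)\to H^n(Z^\circ,\Fcal'_Z)
\end{equation}
is injective. The composite of \eqref{step1}, \eqref{step2} and \eqref{step3} is thus injective. It is induced by the morphism $\Fcal|_{\overline U}\to\Fcal'$, so it factors through $H^n(Z^\circ,\Fcal_Z)$.

\smallskip
\noindent\emph{Step 3: the stalks on $Z^\circ$.}
Let $(x,P,Q)\in Z^\circ(\Bbbk)$. Let $\mu_0$ be the multiplicity of $0$ as a root of $P$, and let $n_\mu$ be the number of nonzero roots of multiplicity $\mu$. Since $P\notin E$,
\[
\Delta:=\mu_0+\sum_{\mu\geq1}(\mu-1)n_\mu=\deg P-\sum_{\mu\geq1}n_\mu\le q+\kappa-1=5(\kappa-1).
\]
Thus $\deg\Pi\le2\Delta\le10(\kappa-1)$. It follows that $P$ is not exceptional and, by \eqref{numerics}, that $2\deg\Pi\le\deg P$.

Since $Q^2$ divides $P$, and $\lfloor\mu/2\rfloor\le\frac23(\mu-1)$ for $\mu\geq3$,
\[
q\le\frac{\mu_0}2+\sum_{\mu\geq2}\Big\lfloor\frac\mu2\Big\rfloor n_\mu\le n_2+\frac23(\Delta-n_2).
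\]
Hence $n_2\geq3q-2\Delta\geq2(\kappa-1)$. At most $(\kappa-1)/2$ of these double roots are unoccupied, so at least $\frac32(\kappa-1)\geq\kappa$ are occupied. By Proposition \ref{pro stalk}, $\Fcal_Z|_{Z^\circ}$ is concentrated in degrees $\geq k+\kappa$. Therefore $H^n(Z^\circ,\Fcal_Z)=0$, which proves \eqref{goal}. \qed

\subsection{Proof of Proposition \ref{pro depth}}
The assertion on $\Fcal$ follows from (P1), since $\Ycal^\circ$ is smooth of dimension $k+r+1$.

Let $\pi^\circ:\Ycal^\circ\to\A^k\times\Gm$ be the projection. By proper base change, $R\pi_*\Fcal$ is obtained from $K=R\pi^\circ_*\Lcal(\Phi)$ by taking the direct image to $\A^k\times\A^1$ and restricting to $s=0$. It suffices to show that $K$ has depth $\geq k+r+1$.

The function $\Phi$ is affine linear on each fibre $\A^r$ of $\pi^\circ$. It is constant on the fibre only if $x$ lies in
\[
V:=\Big\{x\in\A^k\;:\;\sum_{i=1}^k\omega_ix_i^{\nu l+1}=0\text{ for }0\le l<r\Big\}.
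\]
Hence $\mathbb DK\simeq R\pi^\circ_!\Lcal(-\Phi)[2(k+r+1)]$ is concentrated in degree $-2k-2$ and supported on $V\times\Gm$. By Vandermonde's determinant, the Jacobian matrix of the equations of $V$ has rank $r$ wherever the $x_i^\nu$ take at least $r$ distinct values. The other points form a set of dimension at most $r-1\le k-r$. So $\dim(V\times\Gm)\le k-r+1$, which is the required bound. \qed

\section{The local structure at infinity}\label{sec local}

It remains to prove Proposition \ref{pro stalk}. We show that $\Phi$ splits locally as a sum over the roots of $P$, in separate variables, and we treat each summand on its own.

\subsection{Definitions and three lemmas}
Fix a closed point $(x^0,P^0)$ of $Y$, with $P^0$ monic of degree $r'\le r$. We use the chart $P_{r'}=1$ of $\P^r$, and we let $A$ be the completed local ring of $\P^r$ at $P^0$. Put
\[
\sigma=P_r,\qquad\lambda=\frac1{\sigma s^d},\qquad\rho=\frac1s,\qquad\eta=\frac\rho\lambda=\sigma s^{d-1}.
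\]
If $r'<r$, let $S=\A^2$ with coordinates $(\sigma,s)$. If $r'=r$, then $\sigma=1$, and we let $S=\A^1$ with coordinate $s$. In both cases our chart of $\Ycal$ is smooth over $S$. Let $S^\circ=\{\sigma s\neq0\}$. Every polynomial $\dot P$ of degree less than $r'$ is a tangent vector at $P^0$ along which $\sigma$ is constant. A dot denotes the derivative along such a vector.

An \emph{admissible trait} is a morphism $\Spec\Bbbk'[[\varpi]]\to S$, with $\Bbbk'\supset\Bbbk$ algebraically closed, which sends the closed point to $0$ and the generic point into $S^\circ$. On such a trait,
\begin{equation}\label{sizes}
|\rho|>1\qquad\text{and}\qquad|\lambda|\geq|\rho|^d>|\rho|^3 .
\end{equation}
Let $X$ be an affine space, $x\in X(\Bbbk)$, and $\Lcal$ a lisse sheaf on $X\times S^\circ$. We say that $\Lcal$ has \emph{level $\geq n$ at $x$} if, after pullback to any admissible trait, its nearby cycles $(R\Psi\Lcal)_x$ are concentrated in degrees $\geq n$.

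\begin{lem}\label{lem Kunneth}
Suppose that finitely many sheaves $\Lcal_i$ on $X_i\times S^\circ$ have levels $\geq n_i$ at points $x_i$. Let $\Lcal$ be their tensor product on $X\times S^\circ$, where $X=\prod X_i$. Then the stalk at $((x_i),0)$ of the derived direct image of $\Lcal$ to $X\times S$ is concentrated in degrees $\geq\sum n_i$.
\end{lem}

The next lemma is a formal version of Levinson's normal form \cite{Lev61}.

\begin{lem}\label{lem normal}
Let $z=y^\nu$ be a root of $P^0$ of multiplicity $\mu$, and let $m$ be the order of vanishing of $P^0(x^\nu)$ at $y$. There are $w\in A[[x-y]]$ reducing to a uniformizer of $\Bbbk[[x-y]]$, a series $\gamma\in A[[w]]$, an element $t_0\in A$, and polynomials
\begin{equation}\label{phi xi}
\phi(w)=\frac{w^{m+1}}{m+1}+\sum_{1\le l<m}t_lw^l,\qquad\xi(w)=\sum_{0\le l<m}\xi_lw^l
\end{equation}
with $t_1,\dots,t_{m-1}\in\mathfrak m_A$ and $\xi_l\in A$, such that
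\[
f_P(x)=t_0+\phi(w),\qquad x=\xi(w)+\gamma(w)\phi'(w).
\]
If $\nu=2$ and $z=0$, then $t_0=0$ and $\phi,\xi$ are odd.

Call the coefficients $t_l,\xi_l$ in \eqref{phi xi} the \emph{parameters of $z$}, omitting those of even index when $\nu=2$ and $z=0$. Their number $n(z)$ is at most $2\mu$. Their derivatives along $\dot P$ all vanish if and only if $(T-z)^{n(z)}$ divides $\dot P$.
\end{lem}

In the last lemma the coefficients in \eqref{phi xi} are regarded as coordinates on $\A^{2m-1}$. This is the only place where we use that the $h_i$ are distinct.

\begin{lem}\label{lem Airy}
Let $1\le m<d$ and $B\subset\{1,\dots,k\}$. Let $J\subset\A^{2m-1}$ be a linear subspace, and let $\tau\in J(\Bbbk)$ be a point where all the $t_l$ vanish. On $\A^B\times J\times S^\circ$, put
\[
\Phi_B:=\sum_{i\in B}\omega_i\big(\lambda\phi(w_i)+\rho h_i\xi(w_i)\big).
\]
For any signs $\omega_i$, the sheaf $\Lcal(\Phi_B)$ has level $\geq|B|$ at $(0,\tau)$. If $m=2$, $B\neq\emptyset$, $J=\A^3$ and $\xi_1(\tau)\neq0$, it has level $\geq|B|+1$.
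\end{lem}

\subsection{Proof of Proposition \ref{pro stalk}}
We may assume that the stalk of $\Fcal$ at $(x^0,P^0)$ is nonzero. The function $\Phi/\lambda$ is regular at $(x^0,P^0,0)$, and by (P3) its differential relative to $S$ vanishes there. The derivatives in the $x_i$ give $P^0((x_i^0)^\nu)=0$, which proves the first assertion.

For each root $z$ of $P^0$, choose $y_z$ with $y_z^\nu=z$, and let $B_z=\{i:(x_i^0)^\nu=z\}$. If $\nu=2$, replacing $(x_i,\omega_i)$ by $(-x_i,-\omega_i)$ does not change $\Phi$. So we may assume that $x_i^0=y_z$ for $i\in B_z$, the condition $\sum\omega_i=0$ being kept when $\nu=1$. The derivatives in the $P_l$ give
\[
\sum_zz^l\,y_z\sum_{i\in B_z}\omega_i=0\qquad(0\le l<r').
\]
There are at most $r'$ roots, so $\sum_{i\in B_z}\omega_i=0$ in $\Bbbk$ for every $z\neq0$. If $\nu=1$, the same follows for $z=0$.

\smallskip
\noindent\emph{Splitting the phase.}
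Apply Lemma \ref{lem normal} to each root $z$. For $i\in B_z$, put $w_i=w(x_i)+\eta h_i\gamma(w(x_i))$. This lies in the completed local ring $\widehat\Ocal$ of $\Ycal$ at our point, and Taylor's formula gives
\[
f_P(x_i)+\eta h_ix_i\equiv t_0+\phi(w_i)+\eta h_i\xi(w_i)\pmod{\eta^2}.
\]
Multiply by $\lambda\omega_i$ and sum over $i$. The terms $t_0$ disappear, because for each $z$ either $\sum_{i\in B_z}\omega_i=0$ or $t_0=0$. The error is regular, because $\lambda\eta^2=\sigma s^{d-2}$. For a root $z$ of $\Sigma$ we have $m=1$, and $\xi=\xi_0$ is the root $y_z(P)\in A$ of $P(x^\nu)$ which lifts $y_z$. We obtain
\begin{equation}\label{splitting}
\Phi\equiv\sum_{\Pi(z)=0}\Phi_{B_z}+\sum_{\Sigma(z)=0}\frac\lambda2\sum_{i\in B_z}\omega_iw_i^2+\rho\,G\pmod{\widehat\Ocal},
\end{equation}
where $\Phi_{B_z}$ is formed with the parameters of $z$, and
\[
G:=\sum_{\Sigma(z)=0}b_z\,y_z(P),\qquad b_z:=\sum_{i\in B_z}\omega_ih_i\in\F_p.
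\]

\smallskip
\noindent\emph{Independence of the variables.}
We have $\sum_{\Pi(z)=0}n(z)\le2\deg\Pi\le r'$. By Lemma \ref{lem normal} and the Chinese remainder theorem, the parameters of all the roots of $\Pi$ have linearly independent differentials on the space $\{\deg\dot P<r'\}$. These differentials vanish on the multiples of $\Pi^2$.

Let $\Theta$ be the polynomial of degree less than $\deg\Sigma$ such that $\nu y_z^{\nu-1}\Theta(z)=b_z\Pi(z)$ at each root of $\Sigma$. If $\Theta=0$, then $G=0$. Otherwise $\deg\Theta\geq\deg\Pi$, since $P^0$ is not exceptional. In that case take $\dot P=\Pi^2T^{l}$ with $l=\deg\Sigma-1-\deg\Theta$. Then $\deg\dot P<r'$, and
\[
\dot G=-\sum_{\Sigma(z)=0}\frac{b_z\dot P(z)}{\nu y_z^{\nu-1}\Pi(z)\Sigma'(z)}=-\sum_{\Sigma(z)=0}\frac{z^l\Theta(z)}{\Sigma'(z)}.
\]
By Lagrange interpolation, the last sum is the leading coefficient of $\Theta$. So $\dot G\neq0$.

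It follows that the $w_i$, the parameters of the roots of $\Pi$, and $G$ if it is nonzero, become part of a system of formal coordinates of $\widehat\Ocal$ over $\widehat\Ocal_{S,0}$ once their values at our point are subtracted.

\smallskip
\noindent\emph{Conclusion.}
The Artin--Schreier sheaf of an element of $\widehat\Ocal$ is trivial on $\Spec\widehat\Ocal$. By (P4), we may therefore compute our stalk from the right-hand side of \eqref{splitting}, regarded as a function on the product of $S^\circ$ with affine spaces. There is one affine space for each root $z$, and one more for $G$ and the unused coordinates.

The last factor has level $\geq0$. By Lemma \ref{lem Airy}, the factor of $z$ has level $\geq|B_z|$; for a root of $\Sigma$ we take $m=1$ and $J=0$. For an occupied nonzero double root we have $m=2$, and $\xi_1$ reduces to the nonzero value of $dx/dw$ at $w=0$. Its factor therefore has level $\geq|B_z|+1$. Since $\sum_z|B_z|=k$, Lemma \ref{lem Kunneth} completes the proof. \qed

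\subsection{Proof of Lemma \ref{lem Kunneth}}
Put $x=(x_i)$ and $n=\sum n_i$. Over a trait, nearby cycles commute with external tensor products \cite[4.7]{Ill94}. Hence $\Lcal$ has level $\geq n$ at $x$.

Extend $\Lcal$ by zero to $X\times S$. By Orgogozo's theorem \cite[Th\'eor\`eme 2.1]{Org06} (see also \cite[Section 1]{Ill17}), there is a modification $S'\to S$ such that the nearby cycles of $\Lcal$ for $X\times S'\to S'$ commute with every base change. Since $S$ is smooth of dimension at most two, $S'\to S$ is an isomorphism over a punctured neighbourhood of $0$. By proper base change, it suffices to prove the assertion on $X\times S'$, at each closed point $(x,o)$ with $o$ above $0$.

Let $\beta:(X\times S')_{(x,o)}\to S'_{(o)}$ be the map of strict localizations. The stalk in question is
\[
R\Gamma\big(S'_{(o)}\times_SS^\circ,\ R\beta_*\Lcal\big).
\]
The stalk of $R\beta_*\Lcal$ at a geometric point $\bar t$ above $S^\circ$ is the stalk of the nearby cycles at $(x,o,\bar t)$. Choose a trait $\Spec\Bbbk'[[\varpi]]\to S'_{(o)}$ whose closed and generic points map to $o$ and to the image of $\bar t$. It is admissible. By base change, $(R\beta_*\Lcal)_{\bar t}$ is $(R\Psi\Lcal)_x$ for this trait, which is concentrated in degrees $\geq n$. The lemma follows. \qed

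\subsection{Proof of Lemma \ref{lem normal}}
Since $p>d$, we can choose a uniformizer $w^0$ with $f_{P^0}(x)-f_{P^0}(y)=(w^0)^{m+1}/(m+1)$. We lift this identity successively modulo the powers of $\mathfrak m_A$. Changing $w$ and $t_0,\dots,t_{m-1}$ by terms $\delta w$ and $\delta t_l$ with coefficients in $\mathfrak m_A^n$ changes $t_0+\phi(w)$ by
\[
(w^0)^m\,\delta w+\sum_{0\le l<m}(w^0)^l\,\delta t_l\pmod{\mathfrak m_A^{n+1}}.
\]
Every series has exactly one expression of this form. So the lift exists and is unique. Then $A[[x-y]]=A[[w]]$, and Weierstrass division of $x$ by $\phi'$ gives $\xi$ and $\gamma$. If $\nu=2$ and $z=0$, then $f_P$ and $w^0$ are odd. By uniqueness, so are $w$, $t_0+\phi$ and $\xi$.

Now regard $x$ as a series in $w$, and differentiate along $\dot P$ with $w$ fixed. This gives
\[
f_{\dot P}(x)+f_{P^0}'(x)\,\dot x=\dot t_0+\dot\phi(w),
\]
where $f'_{P^0}(x)$ is $w^m$ times a unit. If $\dot\phi=0$, we also have $\dot\xi\equiv\dot x\pmod{w^m}$. Hence $\dot\phi=\dot\xi=0$ if and only if $f_{\dot P}(x)$ is constant modulo $w^{2m}$. This means that $(x-y)^{2m-1}$ divides $\dot P(x^\nu)$.

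If $\nu=2$ and $z=0$, then $n(z)=m=2\mu$, and the condition reads $T^{2\mu}\mid\dot P$. Otherwise $m=\mu$ and $n(z)=2\mu-1$, and it reads $(T-z)^{2\mu-1}\mid\dot P$. \qed

\subsection{Proof of Lemma \ref{lem Airy}}
Fix an admissible trait, and let $\overline K$ be an algebraic closure of its fraction field.

\subsubsection{Reduction to invariants}
The function $\Phi_B$ is a sum of polynomials of degree $m+1<p$ in the separate variables $w_i$. On the generic fibre, the direct image with compact supports of $\Lcal(\Phi_B)$ to $J$ is therefore $\Ecal[-|B|]$, with $\Ecal$ a lisse sheaf. Extend $\Lcal(\Phi_B)$ by zero to $(\P^1)^B\times J$. By proper base change,
\[
(R\Psi\Ecal)_\tau[-|B|]=R\Gamma\big((\P^1)^B\times\{\tau\},\ R\Psi\Lcal(\Phi_B)\big).
\]
On the special fibre above $\tau$, the derivative of $\Phi_B/\lambda$ in $w_i$ is $\omega_iw_i^m$. By (P3), the nearby cycles vanish on $(\A^B\setminus\{0\})\times\{\tau\}$. So their stalk at $(0,\tau)$ is a direct summand of $(R\Psi\Ecal)_\tau[-|B|]$. This proves the first assertion.

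For the second, we must show that $\Ecal$ has no nonzero section on the geometric Milnor fibre of $J$ at $\tau$. That fibre is connected, so we may restrict to the line on which $\xi_0$ and $\xi_1$ keep their values at $\tau$. Write $t=t_1$ and $\beta=\xi_1(\tau)\in\Bbbk^*$, and let $D$ be the geometric Milnor fibre of this line at $t=0$.

Let $\Ai$ be the lisse sheaf of rank two on $\A^1$ with stalks $H^1_c(\A^1,\Lcal(w^3/3+aw))$. The substitution $w_i\mapsto\omega_i\lambda^{-1/3}w_i$ gives
\[
\Ecal|_D\simeq\bigotimes_{i\in B}a_i^*\Ai,\qquad a_i:=\lambda^{2/3}t+\lambda^{-1/3}\rho\beta h_i .
\]
Let $\theta_i:\pi_1(D)\to\mathrm{PGL}_2(\F_\ell)$ be the projective representation attached to $a_i^*\Ai$. We claim that
\begin{equation}\label{claim}
(\theta_i)_{i\in B}\quad\text{has image}\quad\mathrm{PSL}_2(\F_\ell)^B.
\end{equation}
This implies that $\Ecal|_D$ is irreducible of rank $2^{|B|}>1$, and so has no nonzero section.

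\subsubsection{The monodromy of each factor}
By stationary phase (\cite{Lau87}; see \cite{Fu10} for the explicit formula), there is $n$ prime to $p$ such that over $\Bbbk((a^{-1/(2n)}))$,
\begin{equation}\label{Airy infinity}
\Ai\simeq\Lcal\big(\tfrac23(-a)^{3/2}\big)\oplus\Lcal\big(-\tfrac23(-a)^{3/2}\big).
\end{equation}
Both slopes of $\Ai$ at infinity equal $3/2$, so $\Ai$ is absolutely irreducible. Its projective monodromy group is a quotient of $\pi_1(\A^1_\Bbbk)$, and so has no nontrivial quotient of order prime to $p$. As $p>5$, this group lies in $\mathrm{PSL}_2(\F_\ell)$ and is not dihedral, $A_4$, $S_4$ or $A_5$. By Dickson's classification it equals $\mathrm{PSL}_2(\F_\ell)$.

Let $F$ be the completion of $\overline K(u)$ for the Gauss norm with $|u|=1$. Its valuation ring is henselian, with residue field $\Bbbk'(u)$. Sending $t$ to any element of $F$ of norm less than $1$ therefore defines a morphism $\Spec F\to D$.

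Take first $t=\lambda^{-2/3}u$. By \eqref{sizes}, each $a_i$ is then integral and reduces to $u$. So the Galois group of $F$ maps onto $\pi_1(\A^1_\Bbbk)$ through $a_i$. Hence each $\theta_i$ has image $\mathrm{PSL}_2(\F_\ell)$.

\subsubsection{Independence of the factors}
Take now $t=-\rho^{-2}u^{2n}$, and put $\zeta=\lambda/\rho^3$. Then $|\zeta|>1$, and
\[
-a_i=\zeta^{2/3}u^{2n}\big(1-\zeta^{-1}\beta h_iu^{-2n}\big).
\]
This element has norm greater than $1$ and has a $2n$-th root in $F$, so \eqref{Airy infinity} applies over $F$. Up to an element of norm less than $1$, we have $(-a_i)^{3/2}=\zeta u^{3n}-\frac32\beta h_iu^n$. Thus $a_i^*\Ai$ splits over $F$ into two characters whose ratio is
\[
\chi_i=\Lcal\big(\tfrac43\zeta u^{3n}-2\beta h_iu^n\big).
\]

Let $i\neq i'$. The character $\chi_i\chi_{i'}^{-1}$ is nontrivial, because $2\beta(h_{i'}-h_i)u^n$ is not of the form $v^p-v$ in the residue field $\Bbbk'(u)$. The character $\chi_i\chi_{i'}$ is also nontrivial. Otherwise its phase would equal $v^p-v$ with $|v|>1$, and dividing by $\zeta$ and reducing would make $u^{3n}$ a $p$-th power in $\Bbbk'(u)$.

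Therefore $\theta_i$ and $\theta_{i'}$ are not conjugate under $\mathrm{PGL}_2(\F_\ell)$, which is the full automorphism group of the simple group $\mathrm{PSL}_2(\F_\ell)$. By Goursat's lemma, $(\theta_i,\theta_{i'})$ is surjective onto $\mathrm{PSL}_2(\F_\ell)^2$. A subgroup of a product of nonabelian finite simple groups which surjects onto every pair of factors is the whole product. This proves \eqref{claim} and the lemma. \qed

\begin{thebibliography}{BKW25}

\bibitem[ABL21]{ABL21} P. Autissier, D. Bonolis and Y. Lamzouri, \emph{The distribution of the maximum of partial sums of Kloosterman sums and other trace functions}, Compos. Math. 157 (2021).

\bibitem[BBD82]{BBD82} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Bon22]{Bon22} D. Bonolis, \emph{On the size of the maximum of incomplete Kloosterman sums}, Math. Proc. Cambridge Philos. Soc. 172 (2022).

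\bibitem[BKW25]{BKW25} D. Bonolis, E. Kowalski and K. Woo, \emph{Stratification theorems for exponential sums in families}, arXiv:2506.18299.

\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[ES26]{ES26} J. Ellenberg and M. Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, arXiv:2601.01242.

\bibitem[FK01]{FK01} \'E. Fouvry and N. Katz, \emph{A general stratification theorem for exponential sums, and applications}, J. Reine Angew. Math. 540 (2001).

\bibitem[FKM15]{FKM15} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{A study in sums of products}, Philos. Trans. Roy. Soc. A 373 (2015).

\bibitem[Fu10]{Fu10} L. Fu, \emph{Calculation of $\ell$-adic local Fourier transformations}, Manuscripta Math. 133 (2010).

\bibitem[Fuj95]{Fuj95} K. Fujiwara, \emph{Theory of tubular neighborhood in \'etale topology}, Duke Math. J. 80 (1995).

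\bibitem[Ill94]{Ill94} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

\bibitem[Ill17]{Ill17} L. Illusie, \emph{Around the Thom--Sebastiani theorem}, with an appendix by W. Zheng, Manuscripta Math. 152 (2017).

\bibitem[Kat90]{Kat90} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton Univ. Press, 1990.

\bibitem[Kat01]{Kat01} N. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).

\bibitem[KS16]{KS16} E. Kowalski and W. Sawin, \emph{Kloosterman paths and the shape of exponential sums}, Compos. Math. 152 (2016).

\bibitem[Lam20]{Lam20} Y. Lamzouri, \emph{On the distribution of the maximum of cubic exponential sums}, J. Inst. Math. Jussieu 19 (2020).

\bibitem[Lau87]{Lau87} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

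\bibitem[Leb26]{Leb26} K. Lebreton, \emph{The distribution and the structure of the maximum of partial sums in families of trace functions}, arXiv:2608.04249.

\bibitem[Lev61]{Lev61} N. Levinson, \emph{Transformation of an analytic function of several variables to a canonical form}, Duke Math. J. 28 (1961).

\bibitem[Ma26]{Ma26} Z. Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\F_q[t]$}, arXiv:2606.26440.

\bibitem[MV77]{MV77} H. L. Montgomery and R. C. Vaughan, \emph{Exponential sums with multiplicative coefficients}, Invent. Math. 43 (1977).

\bibitem[Org06]{Org06} F. Orgogozo, \emph{Modifications et cycles proches sur une base g\'en\'erale}, Int. Math. Res. Not. (2006).

\bibitem[Saw18]{Saw18} W. Sawin, \emph{A representation theory approach to integral moments of $L$-functions over function fields}, arXiv:1810.01303.

\bibitem[Saw21]{Saw21} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over short intervals in function fields}, Duke Math. J. 170 (2021).

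\bibitem[Spr84]{Spr84} T. A. Springer, \emph{A purity result for fixed point varieties in flag manifolds}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 31 (1984).

\bibitem[Xu20]{Xu20} J. Xu, \emph{Stratification for multiplicative character sums}, Int. Math. Res. Not. (2020).

\end{thebibliography}

\end{document}
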